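\documentclass[10pt, twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newcommand{\bbr}{\mathbb{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[Smooth naked singularities and CMC foliations]{Smooth naked singularities and the breakdown of constant mean curvature foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be the maximal globally hyperbolic development of smooth initial data, either on $S^3$ for the Einstein equations with a massless scalar field, or on $S^3\times T^{n-3}$, $n\geq 4$, for the vacuum equations. We prove that $N$ can contain an expanding hypersurface of constant mean curvature and yet have no maximal hypersurface and no crushing singularity. Hence the CMC global existence conjecture and the strong form of the closed universe recollapse conjecture are false for these equations. We also find developments of expanding data without any closed CMC hypersurface. The main step is to show that, in spherical symmetry, every nontrivial smooth and compactly supported profile of the scalar field has a multiple which forms a naked singularity.
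\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We construct maximal globally hyperbolic developments $N$ of smooth, compact initial data in which the foliation by hypersurfaces of constant mean curvature (CMC) ends after an arbitrarily short time, or does not exist at all. We consider two systems. The first is
\begin{equation}\label{ESF}
\Ric = 2\,d\phi\otimes d\phi,\qquad \Box\phi=0,\qquad \dim N=3+1,
\end{equation}
with Cauchy hypersurface $\calS_0=S^3$. The second is
\begin{equation}\label{EV}
\Ric=0,\qquad \dim N=n+1\geq 5,
\end{equation}
with $\calS_0=S^3\times T^{n-3}$. Both imply the timelike convergence condition. The mean curvature $H$ is taken with respect to the past directed normal, so that expanding hypersurfaces have $H<0$.

\begin{Definition}
A \emph{closed hypersurface} is a smooth, compact, connected, spacelike hypersurface without boundary. It is a \emph{future barrier} for $c\in\bbr$ if $H\geq c$, and a \emph{past barrier} for $c$ if $H\leq c$.
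\end{Definition}

Barriers are the basic hypothesis in the construction of CMC hypersurfaces, by elliptic methods \cite{Ge83}, by the flows of Ecker and Huisken \cite{EH}, and by the volume preserving flows of Makowski \cite{Ma}. It has long been conjectured that the field equations supply them. Our first two theorems show that they need not.

\begin{Theorem}\label{Main1}
Let $a\in\bbr$ and $\eta>0$. For \eqref{ESF}, and for \eqref{EV} with any $n\geq4$, there are $C^\infty$ initial data on $\calS_0$ whose maximal development contains a closed CMC hypersurface, but neither a future barrier for $a+\eta$ nor a past barrier for $a-\eta$. If $a=0$, the initial hypersurface is totally geodesic.
\end{Theorem}

Thus all closed CMC hypersurfaces satisfy $|H-a|<\eta$. For $a<-\eta$ they all expand, and none is maximal.

\begin{Theorem}\label{Main2}
Let $a\neq0$ and $\eta>0$. For \eqref{ESF}, and for \eqref{EV} with any $n\geq4$, there are $C^\infty$ initial data on $\calS_0$ with $|H-a|<\eta$ whose maximal development contains no closed CMC hypersurface.
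\end{Theorem}

In particular, the volume preserving mean curvature flow cannot converge from this initial hypersurface, however well its mean curvature is pinched.

The obstruction in both theorems is a naked singularity, and most of the work consists in producing one from smooth data. A smooth radial function $\phi$ on $\bbr^3$ with support in the unit ball determines time symmetric, asymptotically flat data for \eqref{ESF}, with metric
\begin{equation}\label{data}
\frac{dr^2}{1-\mu}+r^2d\sigma^2,\qquad
r(1-\mu)=\int_0^r\exp\Bigl(-\int_t^r s\,\phi_r(s)^2\,ds\Bigr)dt .
\end{equation}
Here $d\sigma^2$ is the round metric on $S^2$, and $\mu=2m/r$, where $m$ is the Hawking mass. We set
\[
\mu_0=1-\tfrac1{16}e^{-6}.
\]

\begin{Theorem}\label{Main3}
Let $\phi_0\not\equiv0$ be a smooth radial function with support in the unit ball. Then there is $\beta_*>0$ such that the maximal development $N_*$ of the data \eqref{data} with $\phi=\beta_*\phi_0$ has the following properties.
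\begin{enumerate}[\upshape(i)]
\item $0\leq\mu\leq\mu_0$ everywhere. In particular, no sphere of symmetry is trapped.
\item The central timelike geodesic has finite length.
\item Future and past null infinity are incomplete.
\end{enumerate}
\end{Theorem}

We now turn to earlier work. The CMC global existence conjecture goes back to Eardley and Smarr \cite{ES} and to Moncrief and Eardley \cite{ME}, see also Rendall \cite{Re96}. For vacuum, and for matter which does not form singularities on a fixed background, it predicts that the mean curvature of the CMC foliation takes all values permitted by the topology. Starting from an expanding CMC hypersurface, these include all of $(-\infty,0)$. The strong form of the recollapse conjecture \cite{MT,BGT} predicts a maximal hypersurface if $\calS_0$ is $S^3$ or $S^1\times S^2$.

Burnett and Rendall \cite{BR}, building on \cite{Re95}, proved both conjectures for the spherically symmetric solutions of \eqref{ESF} on $S^1\times S^2$ which have a CMC hypersurface. They left the case of $S^3$ open, and identified central singularities as the difficulty. Our solutions of \eqref{ESF} are spherically symmetric, so Theorem \ref{Main1} settles this case negatively. Counterexamples were known for dust \cite{Re96,IR}, which forms singularities already in Minkowski space.

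Spacetimes without closed CMC hypersurfaces were found by Bartnik \cite{Ba} and, in vacuum, by Chru\'sciel, Isenberg and Pollack \cite{CIP}. Their arguments use a time reversing symmetry which also excludes expanding Cauchy hypersurfaces. Dilts and Holst \cite{DH} conjectured that an expanding Cauchy hypersurface forces the existence of a CMC hypersurface, and Galloway and Ling \cite{GL} proved this assuming future timelike completeness. By Theorem \ref{Main2} the conjecture fails for maximal developments, even in vacuum.

That the threshold of collapse for \eqref{ESF} contains naked singularities was discovered numerically by Choptuik \cite{Cho}. The naked singularities of Christodoulou \cite{Ch94}, like the vacuum examples of Rodnianski and Shlapentokh-Rothman \cite{RS}, have initial data of limited differentiability. Reiterer and Trubowitz \cite{RT} gave a computer assisted construction of Choptuik's analytic solution up to slightly beyond the past light cone of the singularity. For perfect fluids, smooth examples are due to Guo, Had\v zi\'c and Jang \cite{GHJ}. We are not aware of an earlier proof that smooth, asymptotically flat data for \eqref{ESF} can have an incomplete null infinity.

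Following Choptuik, we increase the amplitude until regularity is lost. The problem with this argument is that the time of collapse might tend to infinity at the threshold. The limit would then be a regular solution which never disperses, compare the alternative left open by Luk and Oh \cite{LO}. We exclude late collapse in two steps. In Section \ref{secMass} we prove the universal bound $\mu\le\mu_0$ at every sphere which can exchange light signals with the centre. In Section \ref{secDecay} we deduce that, once the incoming radiation has stopped, a central object which does not collapse loses three quarters of its mass in a time proportional to that mass, and we iterate this. Theorem \ref{Main3} follows in Section \ref{secNaked}. In Sections \ref{secGrad} and \ref{secConv} we show that a small copy of $N_*$, glued into a closed universe, forces CMC hypersurfaces to pass smoothly, in the limit, through a prescribed event. In Section \ref{secFol} one such event yields Theorem \ref{Main1} and two yield Theorem \ref{Main2}.

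The vacuum equations in dimension $3+1$ are not covered, and there the conjectures remain open. In view of \cite{Ch99} we do not expect our data to be generic. We also note that the weak form of the recollapse conjecture, finiteness of the lifetime, does hold for our solutions of \eqref{ESF} by \cite{Bu}.

\section{Notation and Definitions}

All data and solutions are smooth. We use the standard facts on the Cauchy problem, see \cite{Ri}. Maximal developments exist, are unique, and inherit the symmetries of their data. In a maximal development, the domain of dependence of an open part of a Cauchy hypersurface is the maximal development of that part. Finally there is Cauchy stability: if data converge smoothly on compact sets, then so do the solutions, on compact subsets of the development of the limit data.

The following facts can be found in \cite{Ge83}, \cite[Theorem 4.2.1, Lemma 4.7.1]{GeCP} and \cite{MT}.

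\begin{Lemma}\label{CMC}
Let $N$ be globally hyperbolic with a compact Cauchy hypersurface and satisfy the timelike convergence condition.
\begin{enumerate}[\upshape(i)]
\item Every closed hypersurface is a Cauchy hypersurface.
\item If $M_1,M_2$ are closed hypersurfaces with $\max_{M_1}H<c<\min_{M_2}H$, then there is a closed hypersurface with $H\equiv c$ in the future of $M_1$ and in the past of $M_2$.
\item For $c\neq0$ there is at most one closed hypersurface with $H\equiv c$.
\end{enumerate}
\end{Lemma}

We denote the future directed unit normal of a spacelike hypersurface by $\nn$ and its second fundamental form by $A$. The linearization of $H$ in the direction $w\nn$ is
\begin{equation}\label{Jacobi}
Lw=-\Delta w+\bigl(|A|^2+\Ric(\nn,\nn)\bigr)w .
\end{equation}

\begin{Remark}\label{KK}
We treat \eqref{EV} by Kaluza--Klein reduction. If $(N,g,\phi)$ solves \eqref{ESF} and $\gamma=1/\sqrt3$, then
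\[
e^{-2\gamma\phi}g+e^{4\gamma\phi}dz_1^2+dz_2^2+\dots+dz_{n-3}^2
\]
is a Ricci flat metric on $N\times T^{n-3}$, for which $\phi$ again solves the wave equation. Maximal developments lift to maximal developments, because the translations and reflections of the torus extend to the maximal vacuum development, which can therefore be reduced again. A spacelike hypersurface of $N$ lifts to one with mean curvature
\begin{equation}\label{Hgamma}
H_\gamma=e^{\gamma\phi}\,(H+\gamma\,\nn\phi).
\end{equation}
We work in dimension $3+1$ throughout, with $\gamma=0$ for \eqref{ESF} and $\gamma=1/\sqrt3$ for \eqref{EV}. In the second case Lemma \ref{CMC} and \eqref{Jacobi} are applied in the lift.
\end{Remark}

\begin{Definition}
A \emph{slice} is a connected, spherically symmetric, spacelike hypersurface in a spherically symmetric solution of \eqref{ESF}.
\end{Definition}

By Lemma \ref{CMC} (iii), a closed hypersurface of nonzero constant mean curvature in such a solution, or in its lift, is a slice, respectively the lift of a slice.

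We identify spheres of symmetry with points of the quotient by the rotations. In null coordinates which increase to the future, the metric is
\[
g=-4\omega\,du\,dv+r^2d\sigma^2 .
\]
For data on $\bbr^3$ such coordinates exist globally, see \cite{Da}. The curves $u=\text{const}$ and $v=\text{const}$ are called \emph{outgoing} and \emph{ingoing rays}, and $\{r=0\}$ is the \emph{centre}. We put
\[
\lambda=r_v,\qquad \nu=r_u,\qquad 1-\mu=1-\frac{2m}r=-\frac{\lambda\nu}\omega .
\]
Where $\lambda>0>\nu$ we use the following quantities, which are essentially those of Christodoulou \cite{Ch86,Ch93}:
\[
K=\frac1{1-\mu},\qquad \theta=\frac{r\phi_v}\lambda,\qquad \zeta=\frac{r\phi_u}\nu,\qquad
\alpha=\theta+\phi,\qquad \chi=\frac{r\alpha_v}\lambda .
\]
They depend neither on the choice of null coordinates nor on a constant rescaling of $g$. The functions $\mu,\theta,\zeta,\chi$ are continuous up to the centre and vanish there. We write $K_0=(1-\mu_0)^{-1}$.

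\section{Evolution equations}

In spherical symmetry the system \eqref{ESF} reads, see \cite{Ch93},
\begin{align}
&(r\lambda)_u=(r\nu)_v=-\omega,\qquad\text{equivalently}\quad r_{uv}=-\omega\mu/r,\label{eqr}\\
&(\lambda/\omega)_v=-r\phi_v^2/\omega,\qquad (\nu/\omega)_u=-r\phi_u^2/\omega,\label{eqRay}\\
&(r\phi_v)_u=-\lambda\phi_u,\label{eqphi}\\
&(\log\omega)_{uv}=2\omega\mu/r^2-2\phi_u\phi_v.\label{eqomega}
\end{align}
Differentiating $2m=r+r\lambda\nu/\omega$ gives
\begin{equation}\label{eqm}
2m_v=-(r\phi_v)^2\,\nu/\omega,\qquad 2m_u=-(r\phi_u)^2\,\lambda/\omega .
\end{equation}
One more derivative, with \eqref{eqRay} and \eqref{eqphi}, yields
\begin{equation}\label{eqmuv}
2r\,m_{uv}=X^2/\omega-2(1-\mu)X,\qquad X=r^2\phi_u\phi_v .
\end{equation}

\begin{Lemma}
Suppose $\lambda>0>\nu$. Write $f'=f_v/\lambda$ and $\partial_rf=f_u/\nu$ for the derivatives with respect to $r$ along outgoing and ingoing rays. Then
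\begin{gather}
(r\phi)'=\alpha,\qquad (r\theta)'=\chi,\qquad 2m'=\theta^2/K,\qquad r\nu'=(K-1)\nu,\label{out}\\
r\partial_r\phi=\zeta,\quad\ \ 2\partial_rm=\zeta^2/K,\quad\ \ r\partial_r\lambda=(K-1)\lambda,\quad\ \ r\partial_r\log(K\lambda)=\zeta^2,\label{in1}\\
r\partial_r(\lambda\theta)=-\lambda\zeta,\qquad r\partial_r(\lambda\alpha)=(K-1)\lambda\phi,\label{in2}\\
r\partial_r\chi=(3-2K)\chi+3(K-1)\theta-K\theta^3.\label{eqchi}
\end{gather}
\end{Lemma}

\begin{proof}
Since $\omega=-K\lambda\nu$, the first three lines follow directly from the definitions and from \eqref{eqr}--\eqref{eqphi} and \eqref{eqm}. They imply $\alpha_u=-(K-1)\theta\nu/r$, $rK'=K\theta^2-K(K-1)$ and $r\theta'=\chi-\theta$. Hence
\[
\alpha_{uv}=-\frac{\lambda\nu}{r^2}\bigl\{K\theta^3+(K-1)(\chi-3\theta)\bigr\},
\]
and \eqref{eqchi} follows by differentiating $\chi=r\alpha_v/\lambda$.
\end{proof}

If $0\leq 2m\leq1$, then $0\leq K-1\leq1/(r-1)$ for $r>1$. On an ingoing ray which starts with $\lambda=1$ we then obtain from \eqref{in1}
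\begin{equation}\label{lambda}
1-1/r\leq\lambda\leq1 .
\end{equation}

Next consider a slice with radial arc length $s$ and unit tangent $e=\partial_s$. We put
\[
\ell_\pm=e\pm\nn,\qquad x=\ell_+r,\qquad y=\ell_-r,
\]
so that $r_s=(x+y)/2$, $\nn r=(x-y)/2$ and $xy=1-\mu$.

\begin{Lemma}
The constraint equations on a slice are
\begin{equation}\label{constraints}
\begin{split}
r\,x_s&=\tfrac12(1+xy)-x^2-rHx-\tfrac12(r\ell_+\phi)^2,\\
r\,y_s&=\tfrac12(1+xy)-y^2+rHy-\tfrac12(r\ell_-\phi)^2 .
\end{split}
\end{equation}
If $\lambda>0>\nu$ and $e$ points outwards, then $x,y>0$, $r\ell_+\phi=x\theta$, $r\ell_-\phi=y\zeta$ and
\begin{equation}\label{mus}
r\,\mu_s=\tfrac12(1-\mu)(x\theta^2+y\zeta^2)-\tfrac12\mu(x+y).
\end{equation}
\end{Lemma}

\begin{proof}
Equations \eqref{eqr} and \eqref{eqRay} say that $\nabla^2r(\ell_+,\ell_-)=\mu/r$ and $\nabla^2r(\ell_\pm,\ell_\pm)=-r(\ell_\pm\phi)^2$. The constraints are the resulting formulas for $\nabla^2r(e,\ell_\pm)$. Furthermore $\nabla_e\ell_\pm=\pm k\ell_\pm$, where $k=-H-(x-y)/r$. This gives \eqref{constraints}. Equation \eqref{mus} follows from \eqref{out} and \eqref{in1}.
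\end{proof}

\section{Mass ratio estimates}\label{secMass}

In this section and the next, $N$ is the maximal development of spherically symmetric data for \eqref{ESF} on $\bbr^3$, and $C$ denotes universal constants.

\begin{Definition}
A point $P$ with $r(P)>0$ is \emph{regular} if its ingoing ray reaches the centre in the future and its outgoing ray reaches the centre in the past. The triangle bounded by these two rays and the centre is denoted by $\Delta(P)$.
\end{Definition}

By global hyperbolicity $\Delta(P)$ is compact, and all of its points off the centre are regular. Since $r\lambda$ and $r\nu$ vanish at the centre, \eqref{eqr} gives $\lambda>0>\nu$ in $\Delta(P)$. Hence $\mu<1$ there, and $0\leq m\leq m(P)$ by \eqref{eqm}.

\begin{Proposition}\label{Buchdahl}
At every regular point there holds $\mu\leq\mu_0$.
\end{Proposition}

\begin{proof}
Let $P$ be regular. We rescale so that $r(P)=1$, and choose null coordinates such that $P=(0,0)$ and $\omega=1$ on the two rays through $P$. Define $U,V>0$ by $r(U,0)=r(0,-V)=\frac34$. By \eqref{eqr} we have $r\lambda=\lambda(P)-u$ on $\{v=0\}$ and $r\nu=\nu(P)-v$ on $\{u=0\}$. The signs of $\lambda$ and $\nu$ therefore imply
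\begin{equation}\label{UV}
UV<\lambda(P)\,|\nu(P)|=1-\mu(P).
\end{equation}

Let $B=[0,U]\times[-V,0]$. Since $r_{uv}\leq0$, every point of $B\cap\Delta(P)$ satisfies
\[
r(u,v)\geq r(u,0)+r(0,v)-1\geq\tfrac12 .
\]
Thus the centre does not meet $B$, and $B\subset\Delta(P)$. Integrating $(r^2)_{uv}=-2\omega$ and using $\frac12\leq r(U,-V)\leq\frac34$, we find
\begin{equation}\label{area}
\tfrac1{16}\leq\int_B\omega\,du\,dv=\tfrac12\bigl(r(U,-V)^2-\tfrac18\bigr)\leq\tfrac14 .
\end{equation}

From \eqref{eqmuv} and $X^2/\omega\geq4|X|-4\omega$ we get $|X|\leq r\,m_{uv}+2\omega$. Hence, in $B$,
\[
|\phi_u\phi_v|\leq 2|X|/r\leq 2m_{uv}+8\omega .
\]
Moreover,
\[
\int_Bm_{uv}\,du\,dv=m(U,0)-m(P)-m(U,-V)+m(0,-V)\leq m(0,-V)\leq\tfrac12 .
\]
Therefore $\int_B|\phi_u\phi_v|\leq3$. Since $\mu\geq0$, equation \eqref{eqomega} now gives
\[
\log\omega(u,v)=-\int_0^u\!\!\int_v^0(\log\omega)_{uv}\leq2\int_B|\phi_u\phi_v|\leq6
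\qquad\text{in }B.
\]
By \eqref{area} we conclude $e^6\,UV\geq\frac1{16}$, and \eqref{UV} completes the proof.
\end{proof}

\section{Decay estimates}\label{secDecay}

Let $\delta>0$ be a small universal constant, which is fixed in the course of this section. The constants $C$ do not depend on $\delta$.

\begin{Definition}
A regular point $P$ is \emph{quiet} if $\mu(P)\leq\delta$, if $\lambda>0$ on the whole outgoing ray through $P$, and if $|\chi|\leq\delta$ on the part $\{r\geq r(P)/2\}$ of this ray.
\end{Definition}

Our goal is the following result.

\begin{Proposition}\label{NoLate}
If $P$ is quiet, then $0\leq\mu\leq\frac13$ in $J^+(P)$.
\end{Proposition}

We need two lemmata.

\begin{Lemma}\label{Outward}
Let $R/8\leq\rho\leq R/2$. Consider a segment of an outgoing ray which begins at $r=\rho$, extends at least to $r=\rho+R/8$, and satisfies $\lambda>0>\nu$ and $|\chi|\leq2\delta$. If $0\leq2m\leq\delta R$ for $r\leq\rho+R/8$, then $\theta^2+\mu\leq C\delta$ on the whole segment.
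\end{Lemma}

\begin{proof}
On $[\rho,\rho+R/8]$ we have $\mu\leq8\delta$, and so $\int\theta^2dr\leq2\delta R$ by \eqref{out}. Hence $\theta^2\leq16\delta$ somewhere in this interval. Then $(r\theta)'=\chi$ yields $|\theta|\leq C\sqrt\delta$ on the segment, and $2m'\leq\theta^2$ yields the bound for $\mu$.
\end{proof}

\begin{Lemma}\label{Loss}
Let $P$ be quiet and $R=r(P)$. Normalize $v$ by $v=r$ on the outgoing ray through $P$. If $\delta$ is small enough, there is a point $P'\in\Delta(P)$ with
\[
r(P')=R/4,\qquad\mu(P')\leq\delta,
\]
such that the outgoing ray through $P'$ has $v\geq R/2$ at $r=R/8$.
\end{Lemma}

\begin{proof}
We rescale so that $R=1/\delta$, and add a constant to $\phi$ so that $\alpha(P)=0$. In $\Delta(P)$ we then have $2m\leq1$, and $K\leq K_0$ by Proposition \ref{Buchdahl}.

We use $(v,r)$, $0\leq r\leq v\leq R$, as coordinates on $\Delta(P)$. In this proof $\partial_v$ is taken at fixed $r$, so that $\partial_vf=\lambda(f'-\partial_rf)$. In particular
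\begin{equation}\label{dv}
\partial_v(r\phi)=\lambda(\theta-\zeta),\qquad 2\partial_vm=b\,(\theta^2-\zeta^2),\qquad\text{where } b=\lambda/K .
\end{equation}
By \eqref{in1} and \eqref{lambda},
\begin{equation}\label{bbound}
C^{-1}\leq b\leq\lambda\leq1\qquad\text{for } r\geq\tfrac1{16}.
\end{equation}
Let $\Lambda\geq 3$ be a large number, to be chosen before $\delta$. By $o(1)$ we denote terms which tend to zero as $\delta\to0$ for fixed $\Lambda$, uniformly in the solution and in $\frac1{16}\leq r\leq\Lambda^2$.

\emph{Step 1: Pointwise bounds.} On the outgoing ray through $P$ we have, for $R/2\leq r\leq R$, the bounds $|\alpha|\leq R^{-1}$ and, by Lemma \ref{Outward}, $|\phi|\leq CR^{-1/2}$. On every ingoing ray in $\Delta(P)$ there holds $\int\zeta^2dr\leq K_0$, and $K-1\leq K_0/r$. We integrate first $r\partial_r\phi=\zeta$ and then the second equation in \eqref{in2} inwards, and obtain
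\begin{equation}\label{alpha}
|\phi|\leq Cr^{-1/2},\qquad|\alpha|\leq C\bigl(R^{-1}+r^{-3/2}\bigr)\qquad\text{for } v\geq R/2,\ r\geq\tfrac1{16}.
\end{equation}

Let $I=[0.6R,\,0.7R]$ and consider an outgoing ray which meets $I\times[\frac1{16},\Lambda^2]$. Along it $dv/dr=1/\lambda$. By \eqref{lambda} and \eqref{bbound}, if $\delta$ is small, the ray has $v\geq R/2$ at $r=\frac1{16}$ and reaches $r=R/4$ before $v=R$. Integrating $(r\phi)'=\alpha$ from $r=\frac1{16}$ we conclude that, on these rays,
\begin{equation}\label{theta}
|\phi|+|\theta|\leq C/r\qquad\text{for }\tfrac1{16}\leq r\leq R/4 .
\end{equation}

\emph{Step 2: Almost monotonicity of the flux.} Fix a smooth function $w\geq0$ with support in $[0.6,0.7]$ and integral one. For $\frac1{16}\leq r\leq\Lambda^2$ define
\[
\av f(r)=\frac1R\int f(v,r)\,w(v/R)\,dv,\qquad
F=r^2\av{b\theta^2},\qquad G=r^2\av{b(\theta-\zeta)^2}.
\]
Note that $|\av{\partial_vf}|\leq CR^{-1}\sup_I|f|$. Hence \eqref{theta} and \eqref{dv} give
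\begin{equation}\label{balance}
F\leq C,\qquad r^2\av{b\zeta^2}=F+o(1).
\end{equation}
Since $b\theta^2=(\lambda\theta)^2/(K\lambda)$, equations \eqref{in1} and \eqref{in2} imply $r\partial_r(b\theta^2)=-2b\theta\zeta-b\theta^2\zeta^2$. Together with \eqref{balance} and \eqref{theta} this yields
\[
r\,\frac{dF}{dr}=G-r^2\av{b\theta^2\zeta^2}+o(1)\geq G-Cr^{-2}F+o(1).
\]
The function $r^{-3}$ is integrable on $[\frac1{16},\infty)$, so $\int_\Lambda^{\Lambda^2}G\,dr/r\leq C$ for small $\delta$. Thus there is $\bar r\in[\Lambda,\Lambda^2]$ with
\begin{equation}\label{rbar}
G(\bar r)\leq\frac C{\log\Lambda},\qquad\text{and}\qquad F(r)\leq CF(\bar r)+o(1)\quad\text{for }\tfrac1{16}\leq r\leq\bar r,
\end{equation}
the latter by Gronwall's inequality.

\emph{Step 3: The static part of the field.} The smallness of $G$ says that $\phi$ is nearly static, which still allows for a multiple of $1/r$. To exclude this we use the regular centre. Put
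\[
Z=\int_0^rs\,\partial_s(s\phi)\,ds=\tfrac12r^2\phi+\tfrac12\int_0^rs\,\zeta\,ds,
\]
where the integrals are taken at fixed $v$. By \eqref{dv} and \eqref{in2},
\[
\partial_vZ=\int_0^rs\,\partial_s(\lambda\theta-\lambda\zeta)\,ds=-r\lambda\zeta .
\]
Let $1\leq r\leq\Lambda^2$. From \eqref{theta} and $\int\zeta^2dr\leq K_0$ we have $|Z|\leq Cr^{3/2}$ for $v\in I$. By \eqref{balance} we have $\av{\zeta^2}\leq Cr^{-2}+o(1)$, and so Minkowski's inequality gives the better bound
\[
\av{Z^2}^{1/2}\leq Cr+\int_1^rs\,\av{\zeta^2}^{1/2}ds\leq Cr+o(1).
\]
Now
\[
o(1)=\av{\partial_v(r\phi Z)}=\av{\lambda(\theta-\zeta)Z}-r^2\av{\lambda\phi\zeta}.
\]
We insert $\phi=\alpha-\theta$ and use \eqref{alpha} to find
\[
r^2\av{\lambda\theta\zeta}=r^2\av{\lambda\alpha\zeta}-\av{\lambda(\theta-\zeta)Z}+o(1)
\leq Cr^{-1/2}+CG^{1/2}+o(1).
\]
Since $b\theta^2\leq\lambda(\theta-\zeta)^2+2\lambda\theta\zeta$, it follows that $F\leq C(G+G^{1/2}+r^{-1/2})+o(1)$. We apply this at $\bar r$ and deduce from \eqref{rbar} that
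\begin{equation}\label{Fsmall}
F(r)\leq C(\log\Lambda)^{-1/2}+o(1)\qquad\text{for }\tfrac1{16}\leq r\leq\Lambda .
\end{equation}

\emph{Step 4: The mass.} At $r=\frac1{16}$ we have $2m\leq\frac1{16}$. By \eqref{in1}, \eqref{bbound}, \eqref{balance} and \eqref{Fsmall},
\[
\av{2m}(\Lambda)\leq\tfrac1{16}+C\int_{1/16}^\Lambda\av{b\zeta^2}\,dr\leq\tfrac1{16}+C(\log\Lambda)^{-1/2}+o(1).
\]
The same bound holds for $2m(v,\Lambda)$ for some $v\in I$. Let $P'$ be the point with $r=R/4$ on the outgoing ray through $(v,\Lambda)$. By \eqref{out} and \eqref{theta},
\[
2m(P')\leq\tfrac1{16}+C(\log\Lambda)^{-1/2}+C\Lambda^{-1}+o(1).
\]
Choosing first $\Lambda$ large and then $\delta$ small, we get $2m(P')\leq\frac14$, that is, $\mu(P')\leq\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{NoLate}]
All outgoing rays with $u\geq u(P)$ start at the centre, so $\nu<0$ and $m\geq0$ on them. Let $R$, $v$ and $P'$ be as in Lemma \ref{Loss}. Let $W$ be the set of points with $u(P)\leq u\leq u(P')$ which either satisfy $v\geq R$, or lie in $\Delta(P)$ and satisfy $v\geq R/2$ and $r\geq R/8$. We claim that
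\begin{equation}\label{claimW}
\lambda>0,\qquad|\chi|\leq\delta,\qquad\mu\leq C\delta\qquad\text{in }W.
\end{equation}

Every outgoing ray enters $W$ at a radius $\rho\in[R/8,R/2]$, and it stays in $\Delta(P)$ at least until $r=\rho+R/8$. If $\rho=R/8$, this holds because $r(P')=R/4$. Otherwise the ray enters at $v=R/2$, and it holds because $\lambda\geq\frac12$ in $W\cap\Delta(P)$.

Fix $p\in W$ with $v(p)\geq R$. We argue by continuity in $u$ on the compact set $W\cap J^-(p)$. As long as $\lambda>0$ and $|\chi|\leq2\delta$, Lemma \ref{Outward} gives $\theta^2+\mu\leq C\delta$. Then $\lambda$ cannot reach zero, since $\mu=1$ at such a point, and \eqref{eqchi} becomes
\[
r\partial_r\chi=\chi+O(\delta^{3/2}).
\]
The past part of an ingoing ray through a point of $W$ stays in $W$ until $u=u(P)$, where $|\chi|\leq\delta$. As $r$ decreases to the future, the last equation preserves the inequality $|\chi|\leq\delta$ if $\delta$ is small. This proves \eqref{claimW}.

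In particular $P'$ is quiet. Iterating, we obtain quiet points $P_0=P$ and $P_{j+1}\in\Delta(P_j)$ with $r(P_j)=4^{-j}R$. The triangles are nested and compact, so the $P_j$ converge to a point of the centre. Let $u_\infty$ be its $u$-coordinate. The estimates \eqref{claimW} for all $j$ cover $J^+(P)\cap\{u<u_\infty\}$, and by continuity they hold on the entire outgoing ray $u=u_\infty$.

For $u\geq u_\infty$ we repeat the continuity argument with entire outgoing rays. Here $|\chi|\leq2\delta$ implies $|\theta|\leq2\delta$ and $\mu\leq4\delta^2$, by integrating \eqref{out} from the centre. Hence $\mu\leq C\delta\leq\frac13$ in all of $J^+(P)$.
\end{proof}

\section{Naked singularities}\label{secNaked}

Let $N_\beta$ be the maximal development of the data \eqref{data} with $\phi=\beta\phi_0$. Let $\Sigma_0$ be the initial hypersurface and $Q$ its sphere $r=1$. The domain of dependence $E$ of $\Sigma_0\cap\{r\geq1\}$ is a part of the Schwarzschild exterior with $2m<1$, and $\phi=0$ in $E$. Its future boundary $\calC$ is the outgoing ray from $Q$. In $J^+(Q)$ we normalize $v$ by $v=r$ on $\calC$.

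As in \cite{RS}, future null infinity is called \emph{incomplete} if the ingoing null geodesics issuing from $\calC$, normalized by $dr=-1$ there, have uniformly bounded affine length.

\begin{proof}[Proof of Theorem \ref{Main3}]
Let $P\in\calC$ be the point with $r=R_0:=1/\delta$. Let $\mathcal R$ be the set of all $\beta\geq0$ for which the ingoing ray from $P$ reaches the centre. Then $0\in\mathcal R$, and $\mathcal R$ is open in $[0,\infty)$ by Cauchy stability.

Let $\beta\in\mathcal R$. Then the ingoing ray from $Q$ also reaches the centre. By time symmetry so does the past continuation of $\calC$, and hence $P$ is regular. Since $\chi=0$ on $\calC$, the point $P$ is quiet. The spacetime is the union of $E$, of $\Delta(P)\cup J^+(P)$, and of the time reflection of the latter set. Propositions \ref{Buchdahl} and \ref{NoLate} therefore give
\begin{equation}\label{global}
0\leq\mu\leq\mu_0\quad\text{in }N_\beta,\qquad\mu\leq\tfrac13\quad\text{in }J^+(P).
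\end{equation}

At a radius where the derivative of $\phi_0$ does not vanish, \eqref{data} shows that $\mu\to1$ as $\beta\to\infty$. Hence there is a smallest $\beta_*>0$ which is not in $\mathcal R$. By Cauchy stability \eqref{global} also holds in $N_*=N_{\beta_*}$. This proves (i). It follows that $\lambda>0>\nu$ in $N_*$, and $2m<1$ by \eqref{eqm}.

Since $\beta_*\notin\mathcal R$, the centre does not meet $J^+(P)$. We extend the normalization $v=r$ to $\Sigma_0\cap\{r\leq1\}$, where then $\lambda=\frac12$. On the future half of the centre we have $0\leq v<R_0$, and $\lambda\leq1$ by \eqref{in1}. Its line element is $2\lambda\,dv$, which proves (ii).

In $J^+(P)$ we have $K-1\leq\frac12$, and so $\lambda\geq\frac12\min(1,r/2)^{1/2}$ by \eqref{in1} and \eqref{lambda}. Integrating $r_v=\lambda$ from $v=R_0$ shows that $r\geq2$ for $v\geq v_1:=R_0+8$. By \eqref{out} and $K-1\leq1/(r-1)$ we then have $|\nu|(u,v)\leq2|\nu|(u,v_1)$ for $v\geq v_1$. Integration in $u$ gives
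\begin{equation}\label{depth}
0\leq v-r\leq2v_1\qquad\text{in }J^+(Q),
\end{equation}
the case $v\leq v_1$ being trivial. By \eqref{eqRay}, $r$ is a concave function of the affine parameter of an ingoing ray. Hence the affine lengths in question are at most $2v_1$. With time symmetry this proves (iii).
\end{proof}

From now on $N_*$ is fixed, and constants may depend on it. For the vacuum case we need to know how fast $\phi$ can grow.

\begin{Lemma}\label{phibound}
In $N_*$ there holds $|\phi|\leq C+\max(0,-\log r)$.
\end{Lemma}

\begin{proof}
It suffices to consider a point $p\notin E$ in the future of $\Sigma_0$. Put $\rho=r(p)$. The ingoing rays through such points start on $\calC\cup(\Sigma_0\cap\{r\leq1\})$, where $\phi$ and $K\lambda$ are bounded. If $\rho\geq1$, the claim follows from $\int\zeta^2dr\leq K_0$.

Let $\rho<1$, and follow the outgoing ray from $p$ to the past until $r=\rho/2$ or until it meets $\Sigma_0$. On this segment $\int\theta^2dr\leq K_0\rho$, so the oscillation of $\phi$ is bounded. We may thus assume that $r=\rho/2$ is reached. Since $0\leq v\leq C$ on the segment by \eqref{depth}, it contains a point $p'$ with $\lambda(p')\geq\rho/C$. The ingoing ray which ends at $p'$ starts at a radius at most $C$, and \eqref{in1} gives $\int\zeta^2\,dr/r\leq C-\log\rho$ on it. Hence
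\[
|\phi(p')|\leq C+\tfrac12\int(1+\zeta^2)\,\frac{dr}r\leq C-\log\rho.\qedhere
\]
\end{proof}

\section{Gradient estimates}\label{secGrad}

We show that a slice of small mean curvature in $N_*$ stays uniformly spacelike, however close it comes to the singularity. For $\gamma=0$ the first part of the argument is that of Malec and \'O~Murchadha \cite{MO}.

\begin{Proposition}\label{Gradient}
There are constants $r_0>1$ and $h_0>0$ such that every slice in $N_*$ which starts at the centre and has $|H_\gamma|\leq h_0$ satisfies $x,y\leq14$ for $r\leq r_0$. If it reaches $r=r_0$, it does so in $E$.
\end{Proposition}

\begin{proof}
By \eqref{Hgamma} we have $rH=re^{-\gamma\phi}H_\gamma-\frac\gamma2(x\theta-y\zeta)$. Given $r_0$, Lemma \ref{phibound} and $\gamma<1$ allow us to choose $h_0$ such that $re^{-\gamma\phi}h_0\leq1$ for $r\leq r_0$. There \eqref{constraints} and \eqref{mus} give
\begin{align*}
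r(\log x-\mu)_s&\leq\frac1x-x+1+\frac x2\bigl(\gamma\theta-\theta^2\bigr)
-\frac y2\bigl(\gamma\zeta+(1-\mu)\zeta^2\bigr)+\frac{x+y}2\\
&\leq\frac1x-x+1+\frac{\gamma^2x}8+\frac{\gamma^2}{8x}+\frac x2+\frac1{2x}
\ \leq\ 1+\frac2x-\frac x3,
\end{align*}
where we used $xy=1-\mu\leq1$. The right-hand side is negative for $x\geq5$. At the centre $x=1$, and $0\leq\mu<1$ throughout. Hence $\log x-\mu\leq\log5$, and so $x\leq14$. By time reflection $y\leq14$.

Since $xy\geq1-\mu_0$, we have $x/(x+y)\leq1-2\kappa$ with a universal $\kappa>0$. We use $r$ as a parameter along the slice. By \eqref{lambda} there is a universal $r_1>1$ such that
\[
\frac{dv}{dr}=\frac x{\lambda(x+y)}\leq1-\kappa\qquad\text{in }J^+(Q)\cap\{r_1\leq r\leq r_0\}.
\]
Choose $r_0=r_1+3v_1/\kappa$. Points with $r>1$ lie in $E\cup J^+(Q)\cup J^-(Q)$. If the slice were in $J^+(Q)$ at $r=r_0$, it would be there for all $r\in[r_1,r_0]$, because $u$ decreases outwards along it. Then $v-r$ would drop by at least $3v_1$, contrary to \eqref{depth}. The set $J^-(Q)$ is excluded by time reflection.
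\end{proof}

In $E$ we have $H_\gamma=H$, and we use the Schwarzschild time $t$ with $t=0$ on $\Sigma_0$. If $H$ is constant, the difference of the equations \eqref{constraints} can be integrated, and the slice is given by
\begin{equation}\label{Schw}
\nn r=-\frac{Hr}3+\frac J{r^2},\qquad
\frac{dt}{dr}=\frac{\nn r}{(1-\mu)\sqrt{1-\mu+(\nn r)^2}},
\end{equation}
with a constant $J$. In Minkowski space the solutions with $J=0$ will be called \emph{hyperboloids}, including the planes with $H=0$. The set $E\cap\{r=r_0\}$ is compact. Hence, for the slices of Proposition \ref{Gradient} with constant $H_\gamma$,
\begin{equation}\label{Jbound}
|J|+|t(r_0)|\leq C .
\end{equation}

\begin{Remark}\label{Dirichlet}
Such slices exist. The ball $\Sigma_0\cap\{r\leq r_0\}$ has $H_\gamma=0$, and \eqref{Jacobi} is invertible on it under Dirichlet conditions. For small $|h|$ the implicit function theorem gives a slice with $H_\gamma\equiv h$ and the same boundary, which depends continuously on $h$. It extends to all $r\geq r_0$ by \eqref{Schw}. We denote the result by $\Sigma_h$.
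\end{Remark}

\section{Gluing and convergence}\label{secConv}

Let $\bar N$ be a spherically symmetric solution of \eqref{ESF} and $S\cong S^3$ a Cauchy slice with a pole $p$. We assume:
\begin{enumerate}[(a)]
\item Near $p$ the spacetime is flat, $\phi$ is constant, and $S$ is a hyperboloid with $H_\gamma\equiv a$.
\item On some band of $S$ both $\ell_+\phi$ and $\ell_-\phi$ are nowhere zero.
\end{enumerate}
Let $N_*^\eps$ be $N_*$ with the metric multiplied by $\eps^2$ and the constant $\phi(p)$ added to the scalar field. A slice with $H_\gamma\equiv h$ in $N_*^\eps$ has mean curvature $H_\gamma=O(\eps)$ in $N_*$. Thus, for bounded $h$ and small $\eps$, Remark \ref{Dirichlet} provides slices $\Sigma_h^\eps\subset N_*^\eps$ with $H_\gamma\equiv h$.

In $N_*^\eps$ the mass is $O(\eps)$, and \eqref{Jbound} becomes $J=O(\eps^2)$, $t(\eps r_0)=O(\eps)$. By \eqref{Schw} we obtain the following lemma.

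\begin{Lemma}\label{Hyperboloid}
Let $\eps\to0$ and $h_\eps\to h$. Slices in $N_*^\eps$ which start at the centre, reach $r=\eps r_0$ and have $H_\gamma\equiv h_\eps$ converge, when continued by \eqref{Schw}, to the hyperboloid with $H_\gamma\equiv h$ through the point $t=r=0$. The convergence is smooth on compact subsets of $\{r>0\}$.
\end{Lemma}

\begin{Lemma}\label{Glue}
For small $\eps$ there are smooth, spherically symmetric data for \eqref{ESF} on $S$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item On a ball around $p$ of fixed area radius $\rho$, they are the data induced on $\Sigma_a^\eps\cap\{r<\rho\}$.
\item As $\eps\to0$ they converge to the original data, smoothly on compact subsets of $S\setminus\{p\}$. In particular $H_\gamma$ converges uniformly on $S$.
\item Beyond the band they are the original data, up to a constant added to $\phi$.
\end{enumerate}
If the original data are time symmetric, so are the new ones.
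\end{Lemma}

\begin{proof}
Choose $\rho$ so small that the sphere $r=\rho$ lies in the region described in (a), and define the data inside by (i). From this sphere up to the band we solve the ordinary differential system formed by \eqref{constraints} and $r_s=(x+y)/2$, keeping the functions $H$ and $\ell_\pm\phi$ of the original data. Near $r=\rho$ this is the system which $\Sigma_a^\eps$ satisfies, so the data are smooth. By Lemma \ref{Hyperboloid} the initial values converge to the original ones, and hence so does the solution.

In the band we keep $H$, interpolate $r$ and $\nn r$ to their original values with a fixed cutoff function, and define $\ell_\pm\phi$ by \eqref{constraints}. By (b) the square roots involved are smooth and converge. Finally we recover $\phi$ by integrating $\phi_s=\frac12(\ell_+\phi+\ell_-\phi)$. Every step preserves time symmetry.
\end{proof}

We say that these data arise by \emph{inserting a singularity at $p$}, and denote their maximal development by $N^\eps$. With two disjoint bands one can insert singularities at both poles. We compare $N^\eps$ with $\bar N$ in Gaussian coordinates based on $S$. By Cauchy stability the solutions converge on compact subsets of the domain of dependence of $S$ with the pole, or poles, removed.

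\begin{Proposition}\label{Pinning}
Let $\eps\to0$, and let $M_\eps\subset N^\eps$ be closed slices with $H_\gamma\equiv h_\eps\to h$. Then in a punctured neighbourhood of $p$ the $M_\eps$ converge, locally smoothly, to the hyperboloid through $p$ with $H_\gamma\equiv h$.
\end{Proposition}

\begin{proof}
The domain of dependence $D$ of the ball in Lemma \ref{Glue} (i) is the same in $N^\eps$ and in $N_*^\eps$. By Lemma \ref{Hyperboloid} the edge of the ball converges to a sphere which is spacelike to $p$. By \eqref{depth} and its time reflection, the set $\{r\leq\eps r_0\}\subset N_*^\eps$ therefore lies in $D$ for small $\eps$, and its null coordinates stay away from those of the two rays which bound $D$. Hence no curve in $N^\eps$ can leave $D$ through this set.

It follows that the whole central geodesic of $N^\eps$ through $p$ lies in $D$. The Cauchy hypersurface $M_\eps$ meets this geodesic, and so it begins as a slice in $N_*^\eps$ which starts at the centre. Since $r$ increases along it and it is closed, it reaches $r=\eps r_0$. Now Lemma \ref{Hyperboloid} applies.
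\end{proof}

\section{Breakdown of the foliation}\label{secFol}

We first provide a background.

\begin{Lemma}\label{Background}
There is a spherically symmetric solution $\bar N$ of \eqref{ESF} which contains a time symmetric Cauchy slice $S^3$ and, for some $a<0$, a closed slice with $H_\gamma\equiv a$. Both slices satisfy \textup{(b)}, and \textup{(a)} at both poles.
\end{Lemma}

\begin{proof}
For a metric $w^4(d\xi^2+d\sigma^2)$ on $\bbr\times S^2$ the time symmetric constraint is $w_{\xi\xi}=\frac14(1-\phi_\xi^2)\,w$. Let $\phi_\xi$ be smooth, positive on $(-1,1)$ and zero elsewhere. After multiplying $\phi$ by a constant, the lowest eigenvalue of $-\partial_\xi^2-\frac14\phi_\xi^2$ is $-\frac14$. Let $w>0$ be an eigenfunction. On $\{\pm\xi\geq1\}$ it is a multiple of $e^{-|\xi|/2}$, so both ends are punctured flat balls. We obtain time symmetric data on $S^3$.

Let $\bar N$ be a thin neighbourhood of the initial slice in the development. It is flat with constant $\phi$ near both central geodesics, and $d\phi$ is spacelike near $\xi=0$.

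Move the initial slice, or its lift, a small distance to the past along its normal geodesics. By \eqref{Jacobi} the resulting slice $M$ has $H_\gamma\leq0$. If $H_\gamma\equiv0$ on $M$, then $A$ and $\Ric(\nn,\nn)$ vanish on all intermediate slices. In that case $\nn\phi=0$, by \eqref{ESF} if $\gamma=0$, and otherwise because $e^{2\gamma\phi}$ is the length of $\partial_{z_1}$. The wave equation would make $\phi$ harmonic on the initial slice, hence constant, which is false.

Thus the potential in \eqref{Jacobi} does not vanish identically on $M$, and we can solve $Lf=-1$. A small deformation of $M$ in the direction $f\nn$ has $H_\gamma<0$. Lemma \ref{CMC} now gives a closed slice with $H_\gamma\equiv a<0$. Near the poles it is a hyperboloid by \eqref{Schw}.
\end{proof}

By scaling and time reversal it suffices to prove the theorems for this value of $a$ and, in the case of Theorem \ref{Main1}, for $a=0$. We may also assume that $\eta$ is small.

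Let $S$ be the slice with $H_\gamma\equiv a<0$, let $p_\pm$ be its poles, and call a fixed sphere between them the equator. For $(h,\tau)$ near $(a,0)$ consider the hyperboloid with $H_\gamma\equiv h$ through the point of the centre at proper time $\tau$ from $p_\pm$. Away from the centre, $H_\gamma=h$ is a regular second order ordinary differential equation for a graph over $S$. The hyperboloid therefore extends to a \emph{cap} which reaches beyond the equator. Let $\Phi_\pm(h,\tau)\in\bbr^2$ be its height and slope at the equator. The two caps form a smooth closed slice exactly when these agree. We put
\[
\Phi(h,\tau)=\Phi_+(h,0)-\Phi_-(h,\tau),\qquad\text{so that}\quad\Phi(a,0)=0 .
\]

\begin{Lemma}\label{Shooting}
If $0<\eta<|a|$ is small, then $\Phi$ maps $\Omega=[a-\eta,a+\eta]\times[-\eta,\eta]$ diffeomorphically onto a neighbourhood of $0$.
\end{Lemma}

\begin{proof}
An element $(\dot h,\dot\tau)$ of the kernel of $d\Phi(a,0)$ gives a normal variation $w$ of $S$ which is $C^1$ across the equator and satisfies $Lw=\dot h$ and $w(p_+)=0$. Moreover $w(p_-)$ is a positive multiple of $\dot\tau$. The potential of $L$ is positive, since $a\neq0$. If $\dot h\neq0$, the maximum principle shows that $w$ has no zero. Hence $\dot h=0$, and then $w=0$ and $\dot\tau=0$.
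\end{proof}

For small $\eta$, the parts of the caps between their poles and the equator are spacelike to both poles. They thus lie in the region where Cauchy stability applies.

\begin{proof}[Proof of Theorem \ref{Main1}]
Insert a singularity at the pole $p_+$ of $S$. If $a=0$, use the time symmetric slice in place of $S$. We show that $N^\eps$ has the required properties for small $\eps$, with $2\eta$ in place of $\eta$.

Suppose that $N^\eps$ has a future barrier for $a+2\eta$, for a sequence $\eps\to0$. The initial slice has $H_\gamma<a+\eta$ by Lemma \ref{Glue}. By Lemma \ref{CMC} there are closed slices $M_\eps$ with $H_\gamma\equiv a+\eta\neq0$ in its future. By Proposition \ref{Pinning} they converge near $p_+$ to the hyperboloid through $p_+$ with $H_\gamma\equiv a+\eta$. By \eqref{Schw} this hyperboloid lies, except for $p_+$, strictly in the past of the one with $H_\gamma\equiv a$, which is the limit of the initial slices. This is a contradiction. Past barriers for $a-2\eta$ are excluded in the same way.

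It remains to find a closed CMC hypersurface. If $a=0$, the initial slice is one. Let $a<0$ and $(h,\tau)\in\Omega$. In $N^\eps$ we use as the cap at $p_+$ the continuation of $\Sigma_h^\eps$. Near $p_-$ the spacetime is still flat, and the caps are defined as before. This gives continuous maps $\Phi^\eps:\Omega\to\bbr^2$. They converge uniformly to $\Phi$, by Lemma \ref{Hyperboloid}, Cauchy stability and continuous dependence for ordinary differential equations. By Lemma \ref{Shooting} and the homotopy invariance of the Brouwer degree, $\Phi^\eps$ has a zero for small $\eps$. This zero is a closed slice with constant $H_\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
Let $\eta$ be as in Lemma \ref{Shooting} and $0<\tau<\eta$. With a fixed cutoff function we deform $S$, in the flat region around $p_-$, into a slice $S'$ which near its pole is the hyperboloid with $H_\gamma\equiv a$ through the point at proper time $\tau$ from $p_-$. We fix $\tau$ so small that $|H_\gamma-a|<\eta$ on $S'$. Then we insert singularities at both poles of $S'$. For small $\eps$ the new data still satisfy $|H_\gamma-a|<\eta$.

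Suppose that $N^\eps$, or its lift, contains a closed hypersurface of constant mean curvature $h_\eps$, for a sequence $\eps\to0$. If $|h_\eps-a|>\eta$, then Lemma \ref{CMC} (ii), applied to this hypersurface and the initial one, yields another with $|h_\eps-a|=\eta$. We may therefore assume that $|h_\eps-a|\leq\eta$ and $h_\eps\to h$. In particular $h_\eps\neq0$, so the hypersurfaces are slices.

By Proposition \ref{Pinning} they converge near each pole of $S'$ to the hyperboloid through that pole with $H_\gamma\equiv h$. By Cauchy stability and continuous dependence, the convergence extends along both caps to the equator. The two limits must agree there, which means $\Phi(h,\tau)=0$. Since $(h,\tau)\in\Omega$ and $\tau\neq0$, this contradicts Lemma \ref{Shooting}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGT} J.~D. Barrow, G.~J. Galloway and F.~J. Tipler, \emph{The closed-universe recollapse conjecture}, Mon. Not. R. Astron. Soc. \textbf{223} (1986), 835--844.

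\bibitem{Ba} R. Bartnik, \emph{Remarks on cosmological spacetimes and constant mean curvature surfaces}, Comm. Math. Phys. \textbf{117} (1988), 615--624.

\bibitem{Bu} G.~A. Burnett, \emph{Closed spherically symmetric massless scalar field spacetimes have finite lifetimes}, arXiv:gr-qc/9404049.

\bibitem{BR} G.~A. Burnett and A.~D. Rendall, \emph{Existence of maximal hypersurfaces in some spherically symmetric spacetimes}, Class. Quantum Grav. \textbf{13} (1996), 111--123; arXiv:gr-qc/9508001.

\bibitem{Cho} M.~W. Choptuik, \emph{Universality and scaling in gravitational collapse of a massless scalar field}, Phys. Rev. Lett. \textbf{70} (1993), 9--12.

\bibitem{Ch86} D. Christodoulou, \emph{The problem of a self-gravitating scalar field}, Comm. Math. Phys. \textbf{105} (1986), 337--361.

\bibitem{Ch93} D. Christodoulou, \emph{Bounded variation solutions of the spherically symmetric Einstein-scalar field equations}, Comm. Pure Appl. Math. \textbf{46} (1993), 1131--1220.

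\bibitem{Ch94} D. Christodoulou, \emph{Examples of naked singularity formation in the gravitational collapse of a scalar field}, Ann. of Math. \textbf{140} (1994), 607--653.

\bibitem{Ch99} D. Christodoulou, \emph{The instability of naked singularities in the gravitational collapse of a scalar field}, Ann. of Math. \textbf{149} (1999), 183--217.

\bibitem{CIP} P.~T. Chru\'sciel, J. Isenberg and D. Pollack, \emph{Initial data engineering}, Comm. Math. Phys. \textbf{257} (2005), 29--42.

\bibitem{Da} M. Dafermos, \emph{Spherically symmetric spacetimes with a trapped surface}, Class. Quantum Grav. \textbf{22} (2005), 2221--2232.

\bibitem{DH} J. Dilts and M. Holst, \emph{When do spacetimes have constant mean curvature slices?}, arXiv:1710.03209.

\bibitem{ES} D.~M. Eardley and L. Smarr, \emph{Time functions in numerical relativity: marginally bound dust collapse}, Phys. Rev. D \textbf{19} (1979), 2239--2259.

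\bibitem{EH} K. Ecker and G. Huisken, \emph{Parabolic methods for the construction of spacelike slices of prescribed mean curvature in cosmological spacetimes}, Comm. Math. Phys. \textbf{135} (1991), 595--613.

\bibitem{GL} G.~J. Galloway and E. Ling, \emph{A CMC existence result for expanding cosmological spacetimes}, arXiv:2410.16619.

\bibitem{Ge83} C. Gerhardt, \emph{H-surfaces in Lorentzian manifolds}, Comm. Math. Phys. \textbf{89} (1983), 523--553.

\bibitem{GeCP} C. Gerhardt, \emph{Curvature Problems}, International Press, Somerville, MA, 2006.

\bibitem{GHJ} Y. Guo, M. Had\v zi\'c and J. Jang, \emph{Naked singularities in the Einstein--Euler system}, Ann. PDE \textbf{9} (2023).

\bibitem{IR} J. Isenberg and A.~D. Rendall, \emph{Cosmological spacetimes not covered by a constant mean curvature slicing}, Class. Quantum Grav. \textbf{15} (1998), 3679--3688.

\bibitem{LO} J. Luk and S.-J. Oh, \emph{Quantitative decay rates for dispersive solutions to the Einstein-scalar field system in spherical symmetry}, Anal. PDE \textbf{8} (2015), 1603--1674.

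\bibitem{Ma} M. Makowski, \emph{Volume preserving curvature flows in Lorentzian manifolds}, arXiv:1104.2213.

\bibitem{MO} E. Malec and N. \'O~Murchadha, \emph{Optical scalars and singularity avoidance in spherical spacetimes}, Phys. Rev. D \textbf{50} (1994), R6033--R6036.

\bibitem{MT} J.~E. Marsden and F.~J. Tipler, \emph{Maximal hypersurfaces and foliations of constant mean curvature in general relativity}, Phys. Rep. \textbf{66} (1980), 109--139.

\bibitem{ME} V. Moncrief and D.~M. Eardley, \emph{The global existence problem and cosmic censorship in general relativity}, Gen. Relativity Gravitation \textbf{13} (1981), 887--892.

\bibitem{RT} M. Reiterer and E. Trubowitz, \emph{Choptuik's critical spacetime exists}, Comm. Math. Phys. \textbf{368} (2019), 143--186.

\bibitem{Re95} A.~D. Rendall, \emph{Crushing singularities in spacetimes with spherical, plane and hyperbolic symmetry}, Class. Quantum Grav. \textbf{12} (1995), 1517--1533.

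\bibitem{Re96} A.~D. Rendall, \emph{Constant mean curvature foliations in cosmological spacetimes}, Helv. Phys. Acta \textbf{69} (1996), 490--500.

\bibitem{Ri} H. Ringstr\"om, \emph{The Cauchy Problem in General Relativity}, European Mathematical Society, Z\"urich, 2009.

\bibitem{RS} I. Rodnianski and Y. Shlapentokh-Rothman, \emph{Naked singularities for the Einstein vacuum equations: the exterior solution}, Ann. of Math. \textbf{198} (2023), 231--391.

\end{thebibliography}

\end{document}
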